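# Null form limits for rough metrics and Burnett's conjecture for the Einstein equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a locally uniform limit of vacuum metrics, with first derivatives bounded in $L^p_{\rm loc}$ for some $p>3$, solves the Einstein–massless Vlasov system. This proves Burnett's conjecture with no symmetry, no gauge condition, and no assumption on the frequencies of the oscillations. The main tool is a trilinear null form theorem for waves on rough metrics.

## 1. Introduction

Our aim is to find the equations satisfied by high-frequency limits of solutions to the Einstein vacuum equations
$$\operatorname{Ric}(g_n)=0. \tag{1.1}$$
The $g_n$ are smooth Lorentzian metrics on a manifold $M$ of dimension $d\ge3$. We assume that there are a Lorentzian metric $g$ and an exponent $p>3$ such that, in local coordinates,
$$g_n\to g\ \text{ locally uniformly},\qquad \partial g_n\ \text{ is bounded in } L^p_{\rm loc}. \tag{1.2}$$

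The limit need not be vacuum. Burnett [2] conjectured, for $p=\infty$ and smooth $g$, that it solves the Einstein–massless Vlasov system. Let $H(x,\xi)=g^{\alpha\beta}(x)\xi_\alpha\xi_\beta$ and $\Sigma=\{H=0\}$. As in [11], a solution of this system consists of $g$ and a nonnegative Radon measure $\mu$ on $S^*M$, carried by $\Sigma$, such that
$$\int_M \operatorname{Ein}(g)^{\alpha\beta}\psi_{\alpha\beta}\,dV_g=\int\psi_{\alpha\beta}\,\xi^\alpha\xi^\beta\,d\mu, \tag{1.3}$$
$$\int\{H,f\}\,d\mu=0. \tag{1.4}$$
Here $\psi$ is any smooth, compactly supported symmetric tensor, and $f$ is any smooth function on $T^*M\setminus0$ that is homogeneous of degree one in $\xi$ and compactly supported in $x$. Both integrands are homogeneous of degree two, so the normalization of $S^*M$ is immaterial. If $g$ is smooth, one can locally choose the normalization to be constant along null geodesics. Then (1.4) says that $\mu$ is invariant under the geodesic flow.

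The formal theory of high-frequency waves is due to Isaacson [13], Choquet-Bruhat [4], and MacCallum and Taub [16]. Green and Wald [8] showed that the effective stress tensor is trace free and satisfies the weak energy condition. Huneau and Luk [10] proved the conjecture under $U(1)$ symmetry in an elliptic gauge, and Guerra and Teixeira da Costa [9] weakened the hypotheses in that setting. Luk and Rodnianski [15] treated angularly regular metrics in a double null gauge. The closest result known to us is that of Huneau and Luk [11]. It needs no symmetry, but assumes a generalized wave gauge and the bounds $|\partial^k(g_n-g)|\le C\lambda_n^{1-k}$ for $k\le2$, with $\lambda_n\to0$. See [12] for a survey.

We remove both of these hypotheses. We also allow unbounded derivatives and a nonsmooth limit.

**Theorem 1.1.** *Suppose that (1.1) and (1.2) hold with $3<p<\infty$. Then there is a nonnegative Radon measure $\mu$, carried by $\Sigma$, which satisfies (1.3) and (1.4). Its projection to $M$ has a density in $L^{p/2}_{\rm loc}$. Along a subsequence, $\mu$ is given in terms of the microlocal defect measure of $g_n-g$ by (2.8).*

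The case $p=\infty$ is included, since (1.2) then holds for every finite $p$. For nonsmooth $g$, the Einstein tensor is the distribution defined by (4.1). Equation (1.4) contains the product of $\partial g\in L^p$ with a density in $L^{p/2}$, so $p=3$ is the limit of the range in which Hölder's inequality gives it a meaning. We do not treat $p\le3$, or the converse question of which solutions of (1.3)–(1.4) occur as limits.

The difficulty in proving (1.4) comes from terms that are cubic in $\partial(g_n-g)$. We reduce their cancellation to the statement
$$\int\chi\,\bigl(A\partial u_n\cdot\partial v_n-\partial u_n\cdot A\partial v_n\bigr)\,\partial w_n\,dx\to0, \tag{1.5}$$
where $u_n,v_n,w_n$ are oscillating waves for $g_n$ and $A$ is an even Fourier multiplier of order zero. The expression in parentheses is a null form, since its symbol vanishes on parallel covectors.

Our approach to (1.5) comes from the work of Smith and Sogge [18] on null form estimates for obstacles and for metrics of bounded curvature. They sort the interaction of two waves by the angle $\delta$ between them. Distinct cones of aperture $\delta$ are almost orthogonal, and the null form gains a factor of $\delta$, which pays for the loss of a smaller power of $\delta$. We use the same decomposition. No parametrix is available for our metrics, so we handle separated directions by a divergence identity. This identity is a version of the trilinear compensated compactness of [10].

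In Section 2 we define $\mu$, and change coordinates so that $g_n-g$ agrees with a wave up to a strongly convergent error. Section 3 contains the proof of (1.5). In Section 4 we deduce Theorem 1.1 from the Lagrangian structure of (1.1), whose role in this problem was brought out in [16] and [9].

## 2. Preliminary Reductions

The measure $\mu$ will be defined invariantly, so it suffices to prove (1.3) and (1.4) near a given point $x_0$. We place a small coordinate ball about $x_0$ in the torus $\mathbb T^d$, and replace $g_n$ by $\rho g_n+(1-\rho)g(x_0)$ for a cutoff $\rho$. We may thus assume that the $g_n$ are smooth Lorentzian metrics on $\mathbb T^d$, that (1.2) holds on $\mathbb T^d$, and that (1.1) holds on an open set $U\ni x_0$. We set $h_n=g_n-g$. Repeated indices are summed, and $\Delta$ and $|\xi|$ are Euclidean.

Let $P_\xi=\xi\xi^T/|\xi|^2$, with $P_0=0$, and let $R_{ij}=\partial_i\partial_j\Delta^{-1}$ be the multiplier with symbol $P_\xi^{ij}$. Denote by $\mathcal A$ the real algebra generated by the $R_{ij}$ and the identity. Its elements are symmetric, and bounded on $L^q$ for $1<q<\infty$. On the unit sphere their symbols are the even polynomials. For these operators Calderón's commutator [3] has an explicit form.

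**Lemma 2.1.** *Let $A\in\mathcal A$ have symbol $a$, and set $B=\partial_kA$ and $b(\xi)=\xi_ka(\xi)$. There are finitely many $A'_{l\iota},A''_{l\iota}\in\mathcal A$ such that, for $f\in W^{1,p}$ and $u\in L^p$,*
$$[B,f]u=\sum_{l,\iota}A'_{l\iota}\bigl(\partial_lf\cdot A''_{l\iota}u\bigr), \tag{2.1}$$
$$\sum_{l,\iota}(A'_{l\iota}\partial_lf)(A''_{l\iota}u)=\sum_{l,\iota}(A''_{l\iota}\partial_lf)(A'_{l\iota}u)=(Bf)\,u. \tag{2.2}$$
*Their symbols satisfy $\sum_\iota a'_{l\iota}a''_{l\iota}=\partial_{\xi_l}b$ for $\xi\ne0$.*

*Proof.* We construct a vector $\beta(\zeta,\eta)$, whose components are polynomials in the entries of $P_\zeta$ and $P_\eta$, such that
$$\zeta\cdot\beta=b(\zeta),\qquad \eta\cdot\beta=b(\eta)\qquad\text{for all }\zeta,\eta\in\mathbb R^d.$$
If $a=1$, take $\beta=e_k$. Next consider the matrix
$$M_m(v)=v_mP_\zeta P_\eta+(P_\zeta e_m)\,v^T(I-P_\eta)+(I-P_\zeta)\,v\,(P_\eta e_m)^T.$$
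It is linear in $v$, and satisfies $M_m(\zeta)=\zeta_mP_\zeta$ and $M_m(\eta)=\eta_mP_\eta$. If $\beta$ works for $b$, then the coefficients of the linear form $v\mapsto\beta_mM_m(v)^{ij}$ work for $b\,P^{ij}$. Induction and linearity give $\beta$ in general.

Write $\beta_l(\zeta,\eta)=\sum_\iota a'_{l\iota}(\zeta)a''_{l\iota}(\eta)$. The two defining identities for $\beta$ give (2.2). Their difference is $b(\zeta)-b(\eta)=(\zeta-\eta)\cdot\beta$, which gives (2.1). Letting $\zeta\to\eta$ gives the last assertion. ∎

Since $[A,f]\partial_ku=[B,f]u-A(u\,\partial_kf)$, it follows that
$$\|[A,f]\partial u\|_{L^{p/2}}\le C\|\partial f\|_{L^p}\|u\|_{L^p},\qquad \|[A,f]\partial u\|_{L^p}\le C\|\partial f\|_{L^\infty}\|u\|_{L^p}. \tag{2.3}$$

We next recall the microlocal defect measures of Gérard [7] and Tartar [21]. Suppose that $u_n=(u_n^I)$ is real and tends weakly to $0$ in $W^{1,p}$. Along a subsequence there is a nonnegative, real symmetric matrix of measures $\nu$ on $\mathbb T^d\times S^{d-1}$, even in $\xi$, such that for $A,A'\in\mathcal A$ and continuous $w$,
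$$\int w\,(A\partial_\alpha u_n^I)(A'\partial_\beta u_n^J)\,dx\to\int w\,aa'\,\xi_\alpha\xi_\beta\,d\nu_{IJ}. \tag{2.4}$$
This $\nu$ is the real part of the usual defect measure in $H^1$. It depends locally on the sequence, and is invariant under smooth changes of coordinates. The projection of $\operatorname{tr}\nu$ to $\mathbb T^d$ is the weak limit of $|\partial u_n|^2$, which lies in $L^{p/2}$. Since $p>3$, (2.4) extends by density to $w\in L^p$.

Write $\nu=\kappa\operatorname{tr}\nu$. For a quadratic form $F(h)=F^{IJ}h_Ih_J$ we let $F\,d\nu$ stand for $F^{IJ}d\nu_{IJ}$. We say that a relation in $(x,\xi,h)$ holds $\nu$-almost everywhere if it holds for $\operatorname{tr}\nu$-almost every $(x,\xi)$ and all $h$ in the range of $\kappa(x,\xi)$.

The localization principle [21] states that, if the matrices $c^{\alpha\beta}$ are continuous and $\partial_\alpha(c^{\alpha\beta}\partial_\beta u_n)\to0$ in $H^{-1}_{\rm loc}(U)$, then
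$$c^{\alpha\beta}\xi_\alpha\xi_\beta\,h=0\qquad\nu\text{-almost everywhere over }U. \tag{2.5}$$
We apply it to $u_n=v_n-v$ in the following situation. The $v_n$ are smooth and converge weakly to $v$ in $W^{1,p}$. The smooth matrices $c_n$ are bounded in $W^{1,p}$ and converge uniformly to $c$. Finally, $c_n^{\alpha\beta}\partial_\alpha\partial_\beta v_n$ is bounded in $L^{p/2}_{\rm loc}(U)$. Then $\partial(c_n\partial v_n)-\partial(c\,\partial v)$ tends weakly to $0$ in $L^{p/2}_{\rm loc}(U)$, and is bounded in $W^{-1,p}$. By compactness and interpolation it tends to $0$ in $H^{-1}_{\rm loc}(U)$. So does $\partial((c_n-c)\partial v_n)$, and (2.5) follows.

For a metric $G$ one has
$$-2\operatorname{Ric}(G)=G^{\alpha\gamma}D_{\alpha\gamma}G+O(|\partial G|^2),\qquad (D_{\alpha\gamma}G)_{\beta\delta}=\partial_\alpha\partial_\gamma G_{\beta\delta}-\partial_\beta V_\delta-\partial_\delta V_\beta, \tag{2.6}$$
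where $V_\delta=\partial_\alpha G_{\gamma\delta}-\frac12\partial_\delta G_{\alpha\gamma}$. Hence $g_n^{\alpha\gamma}D_{\alpha\gamma}g_n$ is bounded in $L^{p/2}_{\rm loc}(U)$. For a symmetric tensor $h$, raise indices with $g$ and put
$$Z_\beta=\xi^\alpha h_{\alpha\beta}-\tfrac12(\operatorname{tr}_gh)\,\xi_\beta,\qquad N=h^{\alpha\beta}h_{\alpha\beta}-\tfrac12(\operatorname{tr}_gh)^2.$$
From now on $\nu$ denotes the defect measure of $h_n$. By (2.5), $Hh=\xi\otimes Z+Z\otimes\xi$ holds $\nu$-almost everywhere over $U$. In particular,
$$Z=0\qquad\nu\text{-almost everywhere on }\Sigma\text{ over }U. \tag{2.7}$$

Suppose that $\xi$ is null and $Z=0$. Complete $L=\xi^\sharp$ to a null frame $L,\underline L,e_1,\dots,e_{d-2}$, with $g(L,\underline L)=-1$. Then $h(L,L)=h(L,e_a)=0$ and $h(L,\underline L)=-\frac12\operatorname{tr}_gh$, so that $N=\sum_{a,b}h(e_a,e_b)^2\ge0$. Neither $Z$ nor $N$ changes if we add a tensor $\xi\otimes v+v\otimes\xi$ to $h$. We define
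$$d\mu=\tfrac14\,\mathbf 1_\Sigma\,N\,|\det g|^{1/2}\,d\nu. \tag{2.8}$$
This measure is nonnegative, and its projection has a density in $L^{p/2}$. Its action on functions homogeneous of degree two does not depend on the chart. A diagonal subsequence therefore defines $\mu$ on all of $S^*M$.

The components of $h_n$ need not behave like waves, because a change of coordinates can produce oscillations in any direction. The rest of this section removes these oscillations.

Let $\Box_n=g_n^{\alpha\beta}\partial_\alpha\partial_\beta$. We call a sequence of smooth real functions $\phi_n$ a *wave sequence* if it is bounded in $W^{1,p}$, converges to some $\phi$ in $L^q$ for every $q<\infty$, and $\Box_n\phi_n$ is bounded in $L^{p/2}_{\rm loc}(U)$. We call $\phi_n-\phi$ its *oscillating part*. By (2.5), the defect measure of an oscillating part is carried by $\Sigma$ over $U$.

Define
$$(\mathcal Zh)_\beta=\partial_\alpha h_{\alpha\beta}-\tfrac12\partial_\beta h_{\alpha\alpha},\qquad \Pi h=h-\partial X-(\partial X)^T,\qquad X=\Delta^{-1}\mathcal Zh.$$
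The entries of $\Pi$ belong to $\mathcal A$. Since $\mathcal Z(\partial V+(\partial V)^T)=\Delta V$, we have $\mathcal Z\Pi=0$, and $\Pi$ annihilates every tensor $\partial V+(\partial V)^T$.

**Lemma 2.2.** *If $\phi_n$ is a wave sequence and $A\in\mathcal A$, then $A\phi_n$ is a wave sequence. The components of $\Pi g_n$ are wave sequences.*

*Proof.* Only the bound on $\Box_n$ needs checking. For $\rho\in C_0^\infty(U)$,
$$\rho\,\Box_nA\phi_n=A(\rho\,\Box_n\phi_n)+[\rho g_n^{\alpha\beta},A]\,\partial_\alpha\partial_\beta\phi_n,$$
which is bounded in $L^{p/2}$ by (2.3). By (2.6), $\Pi D_{\alpha\gamma}=\partial_\alpha\partial_\gamma\Pi$. Thus
$$\rho\,\Box_n\Pi g_n=\Pi\bigl(\rho g_n^{\alpha\gamma}D_{\alpha\gamma}g_n\bigr)+[\rho g_n^{\alpha\gamma},\Pi]\,D_{\alpha\gamma}g_n,$$
and this is bounded for the same reason. ∎

We shall remove $h_n-\Pi h_n$ by a diffeomorphism. The use of the Euclidean Laplacian of a chart to improve coordinates for a Lorentzian metric also occurs in [17]. To keep the diffeomorphism close to the identity in $C^1$, we need a variant of Lipschitz truncation [1].

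**Lemma 2.3.** *Let $1<r<p$. Suppose that $X_n$ is bounded in $W^{2,p}$ and tends to $0$ in $W^{1,p}$. Then there are smooth $X_n'$, bounded in $W^{2,p}$, with $X_n'\to0$ in $C^1$ and $X_n'-X_n\to0$ in $W^{2,r}$.*

*Proof.* Choose $\varepsilon_n\to0$ with $\|X_n\|_{W^{1,1}}\le\varepsilon_n^2$, and drop the index $n$. Let $\Omega$ be the open set where the maximal function of $|X|+|\partial X|$ exceeds $\varepsilon$. Then $|\Omega|\le C\varepsilon$.

Take a Whitney decomposition of $\Omega$ into cubes $Q$ of side $\ell_Q$, with its partition of unity $\varphi_Q$ supported in boundedly overlapping dilates $Q^*\subset\Omega$ [19, Ch. VI]. Let $L_Q$ be the affine function such that $X-L_Q$ and its gradient have mean zero on $Q^*$. Set
$$X'=X-\sum_Q\varphi_Q\,(X-L_Q).$$
By Poincaré's inequality, each term has $W^{2,p}$ norm at most $C\|\partial^2X\|_{L^p(Q^*)}$. The sum is therefore bounded in $W^{2,p}$. It vanishes almost everywhere off $\Omega$, together with its derivatives of order at most two, so its $W^{2,r}$ norm is $O(\varepsilon^{1/r-1/p})$.

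Off $\Omega$ we have $|X'|+|\partial X'|\le\varepsilon$ almost everywhere. On $\Omega$ we have $X'=\sum\varphi_QL_Q$. A fixed dilate of each $Q$ meets the complement of $\Omega$, so the mean of $|X|+|\partial X|$ over that dilate is $O(\varepsilon)$. Hence $|L_Q|+|\partial L_Q|\le C\varepsilon$ on $Q^*$. For neighboring cubes, Poincaré's inequality in $L^1$ gives $|L_Q-L_{Q'}|\le C\varepsilon\ell_Q$ on $Q^*$. Since $\sum\partial\varphi_Q=0$ on $\Omega$, we conclude that $\|X'\|_{W^{1,\infty}}\le C\varepsilon$. Mollifying at a sufficiently small scale completes the proof. ∎

**Lemma 2.4.** *Let $3<r<p$ and $U'\Subset U$. There are smooth Lorentzian metrics $\tilde g_n$ on $\mathbb T^d$ which satisfy (1.2) with the same limit $g$, and are vacuum on $U'$ for large $n$. They give the same measure $\mu$ over $U'$, and $\tilde h_n=\tilde g_n-g$ satisfies $\tilde h_n-\Pi\tilde h_n\to0$ in $W^{1,r}$.*

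*Proof.* Apply Lemma 2.3 to $X_n=\Delta^{-1}\mathcal Zh_n$. Choose smooth matrices $\gamma_n$ converging uniformly to $g^{-1}$, so slowly that $\|\gamma_n\|_{C^2}\|X_n'\|_{C^1}\to0$. Then $Y_n=\gamma_nX_n'$ is bounded in $W^{2,p}$ and tends to $0$ in $C^1$. For large $n$ the map $\Phi_n(x)=x+Y_n(x)$ is a diffeomorphism with $\Phi_n(U)\supset U'$. Define $\tilde g_n$ by $\Phi_n^*\tilde g_n=g_n$, that is,
$$\tilde g_n\circ\Phi_n=(I+\partial Y_n)^{-T}g_n\,(I+\partial Y_n)^{-1}.$$
These metrics satisfy (1.2) and are vacuum on $U'$.

Write $\simeq$ for equality up to a sequence tending to $0$ in $W^{1,r}$. If two sequences are bounded in $W^{1,p}$ and tend to $0$ uniformly, their product is $\simeq0$. The choice of $\gamma_n$ gives $g\,\partial Y_n\simeq\partial X_n'\simeq\partial X_n$. Therefore
$$\tilde g_n\circ\Phi_n\simeq g_n-\partial X_n-(\partial X_n)^T=g+\Pi h_n.$$
Approximating $g$ in $W^{1,p}$ by smooth functions shows that $g\circ\Phi_n\simeq g$. By the chain rule,
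$$(\partial\tilde h_n)\circ\Phi_n-\partial\Pi h_n\to0\quad\text{in }L^r. \tag{2.9}$$
Since $\mathcal Z\Pi=0$, it follows that $\mathcal Z\tilde h_n\to0$ in $L^r$. Hence $\tilde h_n-\Pi\tilde h_n\to0$ in $W^{1,r}$.

It remains to compare the measures. Let $C_nf=f\circ\Phi_n$. Up to an error of relative size $o(1)$ in $L^2$, $C_n$ maps gradients to gradients, by the chain rule. Up to a similar error it maps divergence free fields to divergence free fields, since $\det(\partial\Phi_n)(\partial\Phi_n)^{-1}C_n$ preserves them. The matrix $(R_{ij})$ is the orthogonal projection onto gradients, so $\|[C_n,A]\|_{L^2\to L^2}\to0$ for every $A\in\mathcal A$.

Changing variables in (2.4) and using (2.9), we find that $\tilde h_n$ has the same defect measure as $\Pi h_n$, namely $\Pi(\xi)\,\nu\,\Pi(\xi)^T$. But $\Pi(\xi)h-h$ has the form $\xi\otimes v+v\otimes\xi$. By (2.7) and the remarks following it, the measure (2.8) is unchanged. ∎

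We now replace $g_n,p,U$ by $\tilde g_n,r,U'$. This reduces Theorem 1.1 to the case
$$h_n-\Pi h_n\to0\quad\text{in }W^{1,p}. \tag{2.10}$$
By Lemma 2.2, applied to the new metrics, the components of $\Pi h_n$ are oscillating parts of wave sequences. In particular, $\nu$ is now carried by $\Sigma$ over $U$.

## 3. Null Form Limits

Throughout this section $u^1_n,u^2_n,u^3_n$ are the oscillating parts of wave sequences $\phi^1_n,\phi^2_n,\phi^3_n$. The precise form of (1.5) is as follows.

**Theorem 3.1.** *If $A\in\mathcal A$, and $\chi$ is continuous with compact support in $U$, then for all $i,j,k$,*
$$\int\chi\,\bigl(A\partial_iu^1_n\cdot\partial_ju^2_n-\partial_iu^1_n\cdot A\partial_ju^2_n\bigr)\,\partial_ku^3_n\,dx\to0.$$

Two lemmas are needed, one for separated directions and one for nearly parallel directions. In showing that a limit is zero we may pass to subsequences, so we assume that all defect measures exist. Let $Q(u,v)=g^{\alpha\beta}\partial_\alpha u\,\partial_\beta v$.

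**Lemma 3.2.** *With $\chi$ as above, $\int\chi\,Q(u^1_n,u^2_n)\,\partial_\beta u^3_n\,dx\to0$ for every $\beta$.*

*Proof.* By density we may take $\chi$ smooth. Consider the polarized stress tensor
$$T^\alpha_\beta[v,w]=\partial^\alpha v\,\partial_\beta w+\partial^\alpha w\,\partial_\beta v-\delta^\alpha_\beta\,\partial^\gamma v\,\partial_\gamma w,$$
where at first indices are raised with $g_n$. Then
$$\partial_\alpha T^\alpha_\beta[\phi^2_n,\phi^3_n]=\Box_n\phi^2_n\,\partial_\beta\phi^3_n+\Box_n\phi^3_n\,\partial_\beta\phi^2_n+O\bigl(|\partial g_n||\partial\phi^2_n||\partial\phi^3_n|\bigr).$$
This is bounded in $L^{p/3}_{\rm loc}(U)$. Since $p>3$ and $u^1_n\to0$ in every $L^q$ with $q<\infty$, integration by parts gives
$$\int\chi\,\partial_\alpha u^1_n\,T^\alpha_\beta[\phi^2_n,\phi^3_n]\,dx\to0. \tag{3.1}$$
By uniform convergence we may now raise indices with $g$.

Substitute $\phi^j_n=\phi^j+u^j_n$ in (3.1). The term containing $T[\phi^2,\phi^3]$ tends to $0$ by weak convergence. For the mixed terms we have
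$$\partial_\alpha u^1_n\,T^\alpha_\beta[u^2_n,\phi^3]=Q(u^1_n,u^2_n)\,\partial_\beta\phi^3+\partial^\alpha\phi^3\bigl(\partial_\alpha u^1_n\,\partial_\beta u^2_n-\partial_\beta u^1_n\,\partial_\alpha u^2_n\bigr).$$
The integral of this against $\chi$ tends to $0$ by (2.4), because the defect measure is carried by $\Sigma$. The other mixed term is handled in the same way. What remains of (3.1) is
$$\int\chi\,\Bigl(Q(u^1_n,u^2_n)\,\partial_\beta u^3_n+Q(u^1_n,u^3_n)\,\partial_\beta u^2_n-Q(u^2_n,u^3_n)\,\partial_\beta u^1_n\Bigr)dx\to0.$$
Adding the same statement with $1$ and $2$ interchanged proves the lemma. ∎

For small $\delta>0$, let $\omega$ run over a set of $O(\delta^{1-d})$ unit vectors such that the double caps of radius $\delta$ about $\pm\omega$ have bounded overlap, and the double caps of radius $\delta/2$ cover the sphere. We call a family of symbols $m_\omega$ *adapted* if each $m_\omega$ is even, homogeneous of degree zero, and supported in the corresponding double cone of aperture $\delta$, with $|\partial^\alpha m_\omega|\le C_\alpha\delta^{-|\alpha|}$ on the sphere. We set $m_\omega(0)=0$.

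**Lemma 3.3.** *For an adapted family and any $\varepsilon>0$,*
$$\Bigl(\sum_\omega\|m_\omega(D)f\|_{L^3}^3\Bigr)^{1/3}\le C_\varepsilon\,\delta^{-\varepsilon}\,\|f\|_{L^3}.$$

*Proof.* The map $f\mapsto(m_\omega(D)f)_\omega$ is bounded from $L^2$ to $\ell^2L^2$, by orthogonality. After dilating by $\delta$ in the directions perpendicular to $\omega$, the symbols satisfy the Mikhlin conditions uniformly. Multiplier norms on $\mathbb R^d$ are invariant under linear maps, and they control those on $\mathbb T^d$ by transference [20, Ch. VII]. So the $m_\omega(D)$ are uniformly bounded on $L^q$ for each $3<q<\infty$. The map from $L^q$ to $\ell^qL^q$ therefore has norm at most $C_q\delta^{-(d-1)/q}$. Interpolate, taking $q$ large. ∎

*Proof of Theorem 3.1.* Let $\mathcal S$ be the space of functions $\sigma(x,\xi,\eta,\zeta)$ that are continuous and compactly supported in $x\in U$, with values in the smooth functions on $(S^{d-1})^3$ that are even in each variable. For a product $\sigma=\chi(x)a_1(\xi)a_2(\eta)a_3(\zeta)$, put
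$$\Theta_n(\sigma)=\int\chi\;a_1(D)\partial_iu^1_n\cdot a_2(D)\partial_ju^2_n\cdot a_3(D)\partial_ku^3_n\,dx.$$
By Mikhlin's theorem and expansion in spherical harmonics, $\Theta_n$ extends to $\mathcal S$. There is a $K$ depending only on $d$ such that, uniformly in $n$,
$$|\Theta_n(\sigma)|\le C\sup_x\|\sigma(x,\cdot)\|_{C^K}. \tag{3.2}$$

Call a function $m(x,\xi,\eta,\zeta)$ *negligible* if $\Theta_n(m\sigma)\to0$ for all $\sigma\in\mathcal S$. For the functions $m$ below, (3.2) shows that it is enough to check this when $\sigma$ is a product and $a_1,a_2,a_3$ are the symbols of operators $A_1,A_2,A_3\in\mathcal A$.

First, $m=H(x,\xi)$ is negligible. Indeed, $g^{\alpha\beta}R_{\alpha\beta}A_1\partial_iu^1_n\to0$ in $L^2_{\rm loc}(U)$ by (2.4) and (2.5). This sequence is bounded in $L^p$, so it also tends to $0$ in $L^3_{\rm loc}(U)$.

Second, $m=g^{\alpha\beta}(x)\xi_\alpha\eta_\beta\,\xi_r\eta_s$ is negligible for all $r,s$. Since $R_{\alpha r}\partial_i=R_{ir}\partial_\alpha$, we have
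$$\Theta_n(m\sigma)=\int\chi\,Q\bigl(A_1R_{ir}u^1_n,\,A_2R_{js}u^2_n\bigr)\,\partial_kA_3u^3_n\,dx,$$
which tends to $0$ by Lemmas 2.2 and 3.2.

The same conclusions hold after permuting $\xi,\eta,\zeta$. At a common zero of this finite family of functions $m$, the three covectors are null and mutually orthogonal. Since $g$ is Lorentzian, they are then parallel. If the support of $\sigma\in\mathcal S$ contains no parallel triple, we may write $\sigma=\sum_m m\,\sigma_m$ with $\sigma_m=m\sigma/\sum m^2\in\mathcal S$. Hence $\Theta_n(\sigma)\to0$ for every such $\sigma$.

The integral in the theorem is $\Theta_n\bigl(\chi\,(a(\xi)-a(\eta))\bigr)$. Fix $\delta$, take an adapted partition of unity $\psi_\omega$, and split this integral into the terms
$$\Theta_n\Bigl(\chi\,\bigl(a(\xi)-a(\eta)\bigr)\,\psi_\omega(\xi)\,\psi_{\omega'}(\eta)\,\psi_{\omega''}(\zeta)\Bigr).$$
If the supports of the three cutoffs have no common point on the sphere, the term tends to $0$, as we have just shown. Each index belongs to only $O(1)$ of the remaining triples. For these we write
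$$a(\xi)-a(\eta)=\bigl(a(\xi)-a(\omega)\bigr)-\bigl(a(\eta)-a(\omega')\bigr)+\bigl(a(\omega)-a(\omega')\bigr).$$
The last difference is $O(\delta)$, and the family $\delta^{-1}(a-a(\omega))\psi_\omega$ is adapted. By Hölder's inequality and Lemma 3.3, the remaining terms sum to $O(\delta^{1-3\varepsilon})$, uniformly in $n$. Take $\varepsilon<\frac13$, let $n\to\infty$, and then let $\delta\to0$. ∎

## 4. The Einstein–Vlasov System for the Limit Metric

We use the first order form of the Einstein–Hilbert Lagrangian [14, §§93, 95],
$$|\det G|^{1/2}\,G^{\alpha\beta}\bigl(\Gamma^\gamma_{\alpha\delta}\Gamma^\delta_{\beta\gamma}-\Gamma^\gamma_{\alpha\beta}\Gamma^\delta_{\gamma\delta}\bigr)=\langle c(G)\,\partial G,\partial G\rangle.$$
Here the brackets denote the Euclidean product of components, and $c(G)$ is a symmetric matrix depending smoothly on $G$. The first variation is
$$\mathcal V(G,\psi)=\int\bigl\langle(c'(G)\psi)\,\partial G,\partial G\bigr\rangle+2\bigl\langle c(G)\,\partial G,\partial\psi\bigr\rangle\,dx=-\int\operatorname{Ein}(G)^{\alpha\beta}\psi_{\alpha\beta}\,dV_G. \tag{4.1}$$
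For a continuous metric in $W^{1,p}$, this formula defines the distributional Einstein tensor.

Let $q(G,\xi;h)$ be the value of the Lagrangian when $\partial G=\xi\otimes h$. Apart from the factor $|\det G|^{1/2}$, its two terms are
$$\tfrac12\,\xi^\alpha h_{\alpha\beta}\,\xi_\gamma h^{\gamma\beta}-\tfrac14H\,h^{\alpha\beta}h_{\alpha\beta}\qquad\text{and}\qquad\tfrac14H(\operatorname{tr}h)^2-\tfrac12(\operatorname{tr}h)\,h_{\alpha\beta}\xi^\alpha\xi^\beta.$$
With $H,N,Z$ formed from $G$, we therefore have
$$q=-\tfrac14|\det G|^{1/2}\bigl(HN-2Z^\alpha Z_\alpha\bigr).$$
By (2.7) and (2.10), both $H$ and $Z$ vanish $\nu$-almost everywhere over $U$. It follows that, at $G=g(x)$,
$$\partial_Gq\,d\nu=-\partial_GH\,d\mu,\qquad\partial_\xi q\,d\nu=-\partial_\xi H\,d\mu. \tag{4.2}$$

If $\psi\in C_0^\infty(U)$, then $\mathcal V(g_n,\psi)=0$. Passing to the limit with (2.4) and using (4.2), we obtain
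$$\mathcal V(g,\psi)=-\int\partial_Gq\cdot\psi\,d\nu=-\int\psi_{\alpha\beta}\,\xi^\alpha\xi^\beta\,d\mu. \tag{4.3}$$
This is (1.3).

We turn to (1.4). Since $\mu$ is even in $\xi$, only the odd part of $f$ contributes. The left side of (1.4) is continuous in the $C^1$ norm of $f$ on $U\times S^{d-1}$. Expand $f$ in spherical harmonics, and write each coefficient as a difference of squares. This reduces matters to
$$f=\chi(x)^2\,b(\xi),$$
with $\chi\in C_0^\infty(U)$ real and $b$ as in Lemma 2.1.

As in the linear theory [6], [21], we test the equation against an operator with this symbol. The operator $\mathcal B=\chi B\chi$ is real and skew-adjoint, and we let it act on each component of a tensor. Define
$$\mathcal I(G)=\int\bigl\langle(c'(G)\,\mathcal BG)\,\partial G,\partial G\bigr\rangle-\bigl\langle[\mathcal B,c(G)]\,\partial G,\partial G\bigr\rangle+2\bigl\langle c(G)\,\partial G,[\partial,\mathcal B]G\bigr\rangle\,dx.$$
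Since $[\mathcal B,c]=\chi[B,c]\chi$, Lemma 2.1 shows that this makes sense for continuous metrics in $W^{1,p}$.

**Lemma 4.1.** *We have $\mathcal I(g_n)=0$ and $\mathcal I(g)=-\int\partial_Gq\cdot\mathcal Bg\,d\nu$.*

*Proof.* If $G$ is smooth, the symmetry of $c$ and the skew-adjointness of $\mathcal B$ give
$$2\int\langle c\,\partial G,\mathcal B\,\partial G\rangle\,dx=-\int\langle[\mathcal B,c]\,\partial G,\partial G\rangle\,dx.$$
Thus $\mathcal I(G)=\mathcal V(G,\mathcal BG)$, and the first assertion follows.

For the second, let $J_\varepsilon$ be convolution with an even mollifier, and set $\mathcal B_\varepsilon=\chi J_\varepsilon B\chi$. This operator is smoothing and skew-adjoint. The same computation shows that $\mathcal V(g,\mathcal B_\varepsilon g)$ equals $\mathcal I(g)$ with $\mathcal B$ replaced by $\mathcal B_\varepsilon$.

As $\varepsilon\to0$, both $\mathcal B_\varepsilon g$ and $[\partial,\mathcal B_\varepsilon]g$ converge in $L^p$ to the corresponding expressions with $\mathcal B$. Also,
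$$[J_\varepsilon B,c]=J_\varepsilon[B,c]+[J_\varepsilon,c]\,\partial_kA.$$
Friedrichs' lemma [5, Lemma II.1] states that $[J_\varepsilon,c]\partial_kv\to0$ in $L^{p/2}$ when $c\in W^{1,p}$ and $v\in L^p$. Hence $\mathcal V(g,\mathcal B_\varepsilon g)\to\mathcal I(g)$. Now take $\psi=\mathcal B_\varepsilon g$ in (4.3). ∎

*Proof of Theorem 1.1.* Write $c'=c'(g)$, $W_n=\chi\,\partial g_n$, and $W=\chi\,\partial g$. By (2.3) and the uniform convergence of $g_n$, the following hold up to errors tending to $0$ in $L^p$, for any $A_1\in\mathcal A$:
$$\begin{aligned}
\mathcal Bg_n&=\mathcal Bg+\chi^2Bh_n, &\qquad [\partial,\mathcal B]g_n&=[\partial,\mathcal B]g+\partial(\chi^2)\,Bh_n,\\
\partial_l\,c(g_n)&=c'\partial_lg+c'\partial_lh_n, & A_1W_n&=A_1W+\chi A_1\partial h_n.
\end{aligned} \tag{4.4}$$
By (2.1), the middle term of $\mathcal I(g_n)$ equals
$$-\sum_{l,\iota}\int\bigl\langle(\partial_lc(g_n))\,A''_{l\iota}W_n,\,A'_{l\iota}W_n\bigr\rangle\,dx.$$
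We collect the terms of $\mathcal I(g_n)$ in which $c'$ acts on $h_n$:
$$\mathcal E_n=\int\bigl\langle(c'Bh_n)\,W_n,W_n\bigr\rangle\,dx-\sum_{l,\iota}\int\bigl\langle(c'\partial_lh_n)\,A''_{l\iota}W_n,\,A'_{l\iota}W_n\bigr\rangle\,dx.$$
Up to an error $o(1)$, all other terms are at most quadratic in $\partial h_n$. The linear ones tend to $0$. We evaluate the quadratic ones by (2.4) and the last assertion of Lemma 2.1. The result is
$$\mathcal I(g_n)-\mathcal E_n\to\mathcal I(g)+\int\Bigl(\partial_Gq\cdot\mathcal Bg-\chi^2\,\partial_{\xi_l}b\;\partial_Gq\cdot\partial_lg+b\,\partial_l(\chi^2)\,\partial_{\xi_l}q\Bigr)d\nu.$$
By Lemma 4.1 and (4.2), this says that
$$\mathcal E_n\to\int\{H,\chi^2b\}\,d\mu,\qquad\text{where}\quad\{H,f\}=\partial_\xi H\cdot\partial_xf-\partial_xH\cdot\partial_\xi f.$$

It remains to show that $\mathcal E_n\to0$. Expand both occurrences of $W_n$ in each integral, using (4.4). The terms containing $W$ twice are linear in $\partial h_n$ and tend to $0$.

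Next consider a term of the sum over $l,\iota$ that contains $W$ once. It has two oscillating factors. One is $\partial_lh_n$, and the other is $A''_{l\iota}\partial h_n$ or $A'_{l\iota}\partial h_n$. Their coefficient lies in $L^p$. By (2.4), we may move the operator from the second oscillating factor to the first, with an error $o(1)$. Identity (2.2) then turns the sum into the corresponding part of the first integral in $\mathcal E_n$, and the two cancel.

Finally, the cubic terms of the sum are
$$\sum_{l,\iota}\int\chi^2\,\bigl\langle(c'\partial_lh_n)\,A''_{l\iota}\partial h_n,\,A'_{l\iota}\partial h_n\bigr\rangle\,dx.$$
By (2.10) we may replace $h_n$ by $\Pi h_n$. By Lemma 2.2, the components of $\Pi h_n$ and $A'_{l\iota}\Pi h_n$ are oscillating parts of wave sequences. Since $c'$ is continuous, Theorem 3.1 allows us to move $A''_{l\iota}$ from the second factor to the first. Using (2.10) again and then (2.2), we obtain
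$$\int\chi^2\,\bigl\langle(c'Bh_n)\,\partial h_n,\partial h_n\bigr\rangle\,dx+o(1).$$
This cancels the cubic part of the first integral in $\mathcal E_n$. Hence $\mathcal E_n\to0$, which proves (1.4). ∎

The argument also allows a source that converges strongly. In particular, it covers the vacuum equations with a cosmological constant.

**Theorem 4.2.** *Suppose that smooth Lorentzian metrics $g_n$ satisfy (1.2), with $3<p<\infty$, and that $\operatorname{Ein}(g_n)\to S$ in $L^{p/2}_{\rm loc}$. Then the conclusion of Theorem 1.1 holds, with $\operatorname{Ein}(g)-S$ in place of $\operatorname{Ein}(g)$ in (1.3).*

*Proof.* In Sections 2 and 3, equation (1.1) was used only to bound $\operatorname{Ric}(g_n)$ in $L^{p/2}_{\rm loc}$. The convergence to $S$ is preserved by the diffeomorphisms of Lemma 2.4, since they tend to the identity in $C^1$. The right side of (4.3) acquires the term $-\int S^{\alpha\beta}\psi_{\alpha\beta}\,dV_g$. In Lemma 4.1, both $\lim\mathcal I(g_n)$ and $\mathcal I(g)$ acquire the term $-\int S^{\alpha\beta}(\mathcal Bg)_{\alpha\beta}\,dV_g$. These two terms cancel in the proof of (1.4). ∎
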